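\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\newtheorem*{thmnonumber}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}

\title{Universality and Connectedness of the\\ Homeomorphism Group of the Pseudo-Arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using a projective form of Kat\v{e}tov's construction, we show that the homeomorphism group of the pseudo-arc contains the automorphism group of every countable structure as a closed subgroup. In particular, every zero-dimensional compact metrizable group acts faithfully on the pseudo-arc. We also show that the homeomorphism group of the pseudo-arc is connected.
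\end{abstract}

\section{Introduction}

The pseudo-arc $P$ is universal among chainable continua: each of them is a continuous image of $P$. Irwin and Solecki \cite{IS} explained this by presenting $P$ as a quotient of a projective Fra\"iss\'e limit. Much less is known about the size of the group $\Homeo(P)$. Lewis constructed faithful actions on $P$ of finite cyclic groups \cite{Lper} and of inverse limits of sequences of finite solvable groups \cite{Lcpt}, leaving open whether every zero-dimensional compact metrizable group acts faithfully. In the other direction, he showed that $\Homeo(P)$ contains no nondegenerate continuum \cite{Lconn}. This does not decide an older question, going back to the work of Brechner \cite{Br}: is $\Homeo(P)$ totally disconnected? We refer to the survey \cite{Lsurvey} for both problems. To our knowledge they have remained open, and we solve them here.

Our starting point is a method from the theory of homogeneous structures. Kat\v{e}tov \cite{Ka} built the Urysohn space as a tower over a given metric space, and Uspenskij \cite{Us} used the tower to prove that its isometry group is universal. M\"uller \cite{Mu} isolated the mechanism behind this. If the finitely supported extensions of a structure $X$ can be amalgamated canonically, then automorphisms of $X$ extend to the amalgam, and finite supports make the extension continuous. Iterating produces the Fra\"iss\'e limit together with an action of $\Aut(X)$. Kubi\'s and Ma\v{s}ulovi\'c \cite{KM} gave a functorial formulation.

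We reverse the arrows and build $P$ as an inverse limit over the Cantor fan, on which the group $S_\infty$ of all permutations of $\omega$ acts. At each step we amalgamate all translates of one finitely supported extension. Our amalgam depends on an ordering, so we keep one copy for every ordering; labelled copies are used for a similar purpose by Kwiatkowska, Sullivan and Winkel \cite{KSW}. The new difficulty is that this creates branching, while $P$ must be chainable. We overcome it with a functorial way of unfolding a star into an arc, and obtain the following (Theorem~\ref{main}).

\begin{thmnonumber}
For every countable structure $M$, the topological group $\Aut(M)$ is isomorphic to a closed subgroup of $\Homeo(P)$.
\end{thmnonumber}

In the last two sections we again lift symmetries from a quotient of $P$ to $P$, now for quotients with connected fibres. This part does not depend on the tower. It leads to our second result (Theorem~\ref{connected}).

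\begin{thmnonumber}
The group $\Homeo(P)$ is connected.
\end{thmnonumber}

Throughout, $\Aut(M)$ and $S_\infty$ carry the topology of pointwise convergence, and $\Homeo(P)$ carries the topology of the supremum metric $d$. The compatible metric $d(g,h)+d(g^{-1},h^{-1})$ on $\Homeo(P)$ is complete.

\section{Preliminaries}

All spaces are metric, maps between them are continuous, $I=[0,1]$, and $d_H$ is the Hausdorff distance. An \emph{$\eps$-map} is a map whose fibres have diameter less than $\eps$. A continuum is \emph{chainable} if it has an $\eps$-map to $I$ for every $\eps>0$. The nondegenerate chainable continua are the inverse limits of sequences of copies of $I$ with surjective bonding maps. A continuum is \emph{hereditarily indecomposable} if any two of its subcontinua are nested or disjoint.

\begin{fact}[Bing \cite{B51}]\label{bing}
Up to homeomorphism, $P$ is the only nondegenerate hereditarily indecomposable chainable continuum. Every nondegenerate image of $P$ under a map with connected fibres is homeomorphic to $P$.
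\end{fact}

Call a map $h$ on a continuum \emph{$\eps$-crooked} if, for any two intersecting subcontinua $K$ and $L$, one of $h(K)$, $h(L)$ lies in the closed $\eps$-neighbourhood of the other. This property is preserved under precomposition. Bing's crooked patterns \cite{B48} give the following.

\begin{fact}\label{pattern}
For every $n\geq1$ there is a $2$-crooked map $[0,m]\to[0,n]$, for some integer $m$, which sends $0$ to $0$ and $m$ to $n$ and maps each $[i,i+1]$ affinely onto some $[j,j+1]$, where $i$ and $j$ are integers.
\end{fact}

We also need a form of a theorem of Oversteegen and Tymchatyn \cite{OT}. We recall the argument, since the boundary values matter to us.

\begin{fact}\label{factor}
Let $f:P\to I$ and $e:I\to I$ be maps with $e(0)=0$ and $e(1)=1$, and let $\eps>0$. There is a map $w:P\to I$ with $|e\circ w-f|<\eps$ such that $w=0$ on $f^{-1}(0)$ and $w=1$ on $f^{-1}(1)$.
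\end{fact}

\begin{proof}
The maps $e$ for which this holds for all $f$ and $\eps$ include the increasing homeomorphisms, and are closed under composition and uniform limits. We may thus assume that $e$ is piecewise linear, has no constant pieces and maps $(0,1)$ into $(0,1)$. By repeatedly factoring out the zigzag around a monotone piece with shortest image, we may assume that $e$ rises to $b$, falls to $a$ and rises to $1$, where $0<a<b<1$.

Let $\tau>0$ be small. By the Krasinkiewicz--Minc characterization of hereditary indecomposability \cite{KrM}, $P$ is a union of closed sets $P_0\supseteq\{f\leq a\}$, $P_1$ and $P_2\supseteq\{f\geq b\}$ with
\[
P_0\cap P_2=\emptyset,\qquad P_0\cap P_1\subseteq\{f>b-\tau\},\qquad P_1\cap P_2\subseteq\{f<a+\tau\}.
\]
We may take $P_1\subseteq\{a\leq f\leq b\}$. Let $\vartheta:I\to I$ be the identity outside $(a,b)$, equal to $a$ on $[a,a+\tau]$, equal to $b$ on $[b-\tau,b]$, and affine in between. On $P_0,P_1,P_2$, define $w$ by applying the inverses of the three respective branches of $e$ to $\vartheta\circ f$. The definitions agree on overlaps, and $|e\circ w-f|\leq\tau$.
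\end{proof}

\section{Amalgamation of Stars}

A \emph{star} is a finite tree with a root $o$ which is the union of one or more arcs, its \emph{arms}, that start at $o$ and are otherwise disjoint. The other end of an arm is its \emph{tip}. We regard a star as a simplicial complex with the path metric in which edges have length $1$. A \emph{morphism} of stars is a surjective simplicial map which preserves the root and maps each arm onto an arm. It may collapse edges.

\begin{defi}
A \emph{system} $X$ assigns a star $X_A$ to each nonempty finite $A\subseteq\omega$, and a morphism $\alpha^*:X_B\to X_A$ to each injection $\alpha:A\to B$, with $\id^*=\id$ and $(\beta\alpha)^*=\alpha^*\beta^*$. A \emph{cover} $p:Y\to X$ is a family of root-preserving continuous surjections $p_A:Y_A\to X_A$ commuting with all $\alpha^*$.
\end{defi}

The maps in a cover need not be simplicial. Dividing every edge of every $X_A$ into $M$ equal parts gives a system with the same spaces and maps, in which distances are multiplied by $M$.

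The first lemma is the analogue of the amalgamation step in \cite{Mu}. We choose one crooked extension of $X_A$ and amalgamate its translates along all injections $A\to B$.

\begin{lem}\label{crook}
For every system $X$, nonempty finite $A$ and $\eps>0$, there is a cover $p:Y\to X$ such that $p_A$ is $\eps$-crooked on each arm of $Y_A$.
\end{lem}

\begin{proof}
After subdividing, it suffices to treat $\eps=2$.

Let $R_B$ be the possibly empty set of injections $A\to B$. Given a linear order $\alpha_1\prec\dots\prec\alpha_k$ on $R_B$, form a star $X_B[\prec]$ by replacing each edge of $X_B$ with a path of segments labelled
\[
\alpha_1,\dots,\alpha_k,*,\alpha_k,\dots,\alpha_1.
\]
The $*$-segment is one edge. Each $\alpha$-segment has two edges, and its midpoint is an \emph{$\alpha$-mark}. Similarly, form $Z$ from $X_A$ using the labels $\bullet,*,\bullet$, and call the midpoints of its $\bullet$-segments \emph{marks}. Collapsing all segments other than the $*$-segments gives morphisms $X_B[\prec]\to X_B$ and $Z\to X_A$.

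For $\alpha\in R_B$, lift $\alpha^*$ to $\alpha^\sharp:X_B[\prec]\to Z$ as follows. Over an edge collapsed by $\alpha^*$, collapse everything. Over any other edge, send the $\alpha$-segments isomorphically to the $\bullet$-segments and the $*$-segment to the $*$-segment, and collapse the rest. Suppose that $\beta:B\to B'$ is injective and that $\prec$ is the pullback of an order $\prec'$ on $R_{B'}$ along $\alpha\mapsto\beta\alpha$. Then $\beta^*$ lifts in the same way to a morphism $X_{B'}[\prec']\to X_B[\prec]$, sending $\beta\alpha$-segments to $\alpha$-segments. These lifts are functorial, and $\alpha^\sharp\beta^*=(\beta\alpha)^\sharp$.

Apply Fact~\ref{pattern} to each arm of $X_A$, and replace each turning value by a mark of that arm lying above it. This gives a star $Z'$, with one arm for each arm of $Z$, and a morphism $c:Z'\to Z$ which preserves tips, collapses no edge and turns only above marks. The composite $Z'\to Z\to X_A$ is $2$-crooked on each arm. Away from its turning points, $c$ is a local homeomorphism.

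Let $Y_B[\prec]$ be the component of $(o,(o)_\alpha)$ in the fibre product
\[
\{(x,(z_\alpha)_{\alpha\in R_B})\in X_B[\prec]\times (Z')^{R_B} : c(z_\alpha)=\alpha^\sharp(x)\text{ for all }\alpha\}.
\]
If $z_\alpha$ is a turning point, then $x$ is an $\alpha$-mark at which $\alpha^\sharp$ is a local homeomorphism. So at most one $z_\alpha$ is a turning point. Where there is none, projection to $x$ is a local homeomorphism. Where there is one, the fibre product is locally an open arc parametrized by that $z_\alpha$.

The part above an arm of $X_B[\prec]$ is therefore a compact $1$-manifold, whose boundary consists of the points above the root and the tip. Only one point lies above the root. Its component in this manifold is an arc, and the other end of that arc is its only point above the tip. Thus $Y_B[\prec]$ is a star with one arm above each arm of $X_B[\prec]$. Its vertices are the points above vertices.

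Let $Y_B$ be the union of the $Y_B[\prec]$, over all orders $\prec$, with the roots identified. For $\beta$, $\prec'$ and $\prec$ as above, map $Y_{B'}[\prec']$ to $Y_B[\prec]$ by
\[
(x,(z_{\alpha'})_{\alpha'\in R_{B'}})\longmapsto(\beta^*x,(z_{\beta\alpha})_{\alpha\in R_B}).
\]
These maps are simplicial and functorial. The image of an arm lies in an arm and contains the root and a point above a tip, so it is the whole arm. Every order on $R_B$ is a pullback, so $Y_{B'}\to Y_B$ is onto. Hence $Y$ is a system, and the projections $p_B:Y_B\to X_B$ form a cover. On each arm, $p_A$ factors through an arm of $Z'$ by the coordinate $z_{\id}$, so it is $2$-crooked there.
\end{proof}

We now turn to chainability. A \emph{schedule} of a star $X$ is an enumeration $s=(v_0,\dots,v_n)$ of its vertices such that $v_0=o$ and the indices increase along each arm. If $\varphi:X'\to X$ is a morphism and $s'=(v'_0,\dots,v'_{n'})$ is a schedule of $X'$, let $\varphi s'$ list the vertices of $X$ in order of first occurrence among the $\varphi(v'_l)$. This is a schedule, and the operation respects composition.

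\begin{defi}
Let $s=(v_0,\dots,v_n)$ be a schedule of $X$. For every nonempty $S\subseteq\{1,\dots,n\}$ take a copy $\{S\}\times[o,v_{\min S}]$ of the arc from $o$ to $v_{\min S}$. The \emph{unfolding} $H(X,s)$ is obtained by the identifications
\[
(S,o)\sim(S\triangle\{1\},o)\quad\text{if }S\neq\{1\},\qquad
(S,v_i)\sim(S\triangle\{i+1\},v_i)\quad\text{if }i=\min S<n.
\]
Its root is $(\{1\},o)$, and it projects onto $X$ by $(S,x)\mapsto x$.
\end{defi}

The pieces are arranged as in the reflected Gray code, and $H(X,s)$ is an arc from $(\{1\},o)$ to $(\{n\},v_n)$. Indeed, by induction the sets not containing $n$ form an arc. Their unions with $\{n\}$ form a second copy, joined to the first at the far end, and the piece $\{n\}$ is attached to the remaining end of this copy.

\begin{lem}\label{unfold}
Each morphism $\varphi:X'\to X$ and schedule $s'$ of $X'$ determine a morphism $H(\varphi):H(X',s')\to H(X,\varphi s')$ lying over $\varphi$. This assignment respects identities and composition.
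\end{lem}

\begin{proof}
Write $s'=(v'_0,\dots,v'_{n'})$ and $\varphi s'=(v_0,\dots,v_n)$. Let $m(i)$ be the least $l$ with $\varphi(v'_l)=v_i$, and define $f(l)$ by $\varphi([o,v'_l])=[o,v_{f(l)}]$. Then $m$ is strictly increasing, $m(0)=0$, and
\begin{equation}\label{rigid}
f(m(i))=i,\qquad f(l)\leq i\ \text{ for }l\leq m(i).
\end{equation}
For a set $S$ put $S^+(j)=\min\{l\in S:l>j\}$, with $\min\emptyset=\infty$ and $f(\infty)=\infty$. Define
\[
f_*S=\{i\in\{1,\dots,n\}: f(S^+(m(i-1)))\leq i\},\qquad H(\varphi)(S,x)=(f_*S,\varphi(x)).
\]
We claim that
\begin{equation}\label{next}
(f_*S)^+(j)=\max\{j+1,\ f(S^+(m(j)))\}\qquad(0\leq j<n).
\end{equation}
Put $r=S^+(m(j))$. If $f(r)\leq j+1$, then $j+1\in f_*S$. Otherwise consider $j<i\leq\min\{f(r),n\}$. By \eqref{rigid} we have $r>m(i-1)$, so $S^+(m(i-1))=r$. Hence $i\in f_*S$ exactly when $i=f(r)$, which proves \eqref{next}.

Taking $j=0$ gives $\min f_*S=\max\{1,f(\min S)\}$, so $H(\varphi)$ is defined on each piece. It also respects the identifications. Replacing $S$ by $S\triangle\{1\}$ changes $S^+(j)$ only for $j=0$, so it changes $f_*S$ at most at $1$. If $l=\min S$, replacing $S$ by $S\triangle\{l+1\}$ changes $S^+(j)$ only for $j=l$. This leaves $f_*S$ unchanged unless $l=m(i)$ for some $i<n$. In that case $f_*S$ changes at most at $i+1$, while $\min f_*S=i$ and $\varphi(v'_l)=v_i$.

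Thus $H(\varphi)$ is a simplicial map over $\varphi$. Since $f_*\{1\}=\{1\}$ and $f_*\{m(n)\}=\{n\}$, it preserves the root and its image contains the tip. So it is onto.

Identities are clearly respected. Let $\psi:X''\to X'$ carry a schedule $s''$ to $s'$, with associated functions $g$ and $\tilde m$. The functions associated with $\varphi\psi$ are $fg$ and $\tilde m m$. Given $S$ and $i$, put $j=m(i-1)$ and $r=S^+(\tilde m(j))$. By \eqref{next},
\[
i\in f_*g_*S\iff f(\max\{j+1,g(r)\})\leq i.
\]
Since $j+1\leq m(i)$, we have $f(l)\leq i$ for all $l\leq j+1$. The right-hand side is therefore equivalent to $f(g(r))\leq i$, that is, to $i\in(fg)_*S$.
\end{proof}

A single schedule will not be invariant under the symmetries of a system. We use instead an invariant family of schedules which all look alike at a coarser scale.

\begin{lem}\label{chain}
For every system $X$, nonempty finite $A$ and $\eps>0$, there are a cover $p:Y\to X$ and maps $\pi:Y_A\to I$ and $j:I\to X_A$ with $\pi(o)=0$ and $d(j\pi,p_A)\leq\eps$.
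\end{lem}

\begin{proof}
After subdividing, it suffices to treat $\eps=1$. Number the edges of $X_A$ by $1,\dots,M$, and let $\bar X$ be the $M$-fold subdivision of $X$. Define a morphism $\rho:\bar X_A\to X_A$ as follows. In edge number $i$, stretch the $i$-th small edge, counted from the side of the root, over the whole edge, and collapse the others. In the metric of $X_A$, the map $\rho$ moves points by at most $1$.

Identify $N\in\omega$ with $\{0,\dots,N-1\}$. Call a schedule \emph{breadth-first} if it lists the vertices by nondecreasing distance from the root. For $N\geq|B|$ put
\[
\Sigma_N(B)=\{\alpha^*s:\ \alpha:B\to N\text{ is injective and }s\text{ is a breadth-first schedule of }\bar X_N\}.
\]
If $\beta:B\to B'$ is injective and $N\geq|B'|$, then $\beta^*\Sigma_N(B')=\Sigma_N(B)$. Each $\bar X_B$ has finitely many schedules. So, along a suitable subsequence of the integers $N$, each $\Sigma_N(B)$ is eventually constant, say equal to $\Sigma(B)$. Let $Y_B$ be the star with arms $H(\bar X_B,s)$ for $s\in\Sigma(B)$. By Lemma~\ref{unfold}, $Y$ is a system and the projections form a cover $p:Y\to X$.

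We claim that $\rho s$ is the same for all $s\in\Sigma_N(A)$. Permutations of $N$ act on $\bar X_N$ by automorphisms, so we may fix $\alpha:A\to N$. Let $v\neq o$ be a vertex of $X_A$, let $i$ be the number of the last edge of $[o,v]$, and let $h(v)$ be the distance in $X_N$ from $o$ to $(\alpha^*)^{-1}(v)$. Along an arm of $X_N$, the edge ending at the first preimage of $v$ is the first edge mapped onto edge number $i$, and it is mapped in the direction away from the root. Hence the distance in $\bar X_N$ from $o$ to $(\rho\alpha^*)^{-1}(v)$ is
\[
M(h(v)-1)+i.
\]
These numbers are distinct for distinct $v$. They therefore determine the order of first occurrences for every breadth-first schedule, which proves the claim.

Let $s_0$ be the common value of $\rho s$ for $s\in\Sigma(A)$, and identify $H(X_A,s_0)$ with $I$, the root being $0$. Let $\pi$ be $H(\rho)$ on each arm of $Y_A$, and let $j$ be the projection to $X_A$. Then $j\pi=\rho p_A$.
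\end{proof}

\section{A Projective Kat\v{e}tov Construction}

We first combine the two constructions into one step of the tower.

\begin{lem}\label{step}
For every system $X$, nonempty finite $A$ and $\eps>0$, there is a cover $p:Y\to X$ such that $p_A$ is $3\eps$-crooked and lies within $\eps$ of a map factoring through $I$.
\end{lem}

\begin{proof}
Take $p':Z\to X$, $\pi$ and $j$ from Lemma~\ref{chain}. Choose $\tau>0$ such that $j$ sends points at distance at most $\tau$ to points at distance at most $\eps$. By Lemma~\ref{crook} and the uniform continuity of $\pi$, there is a cover $p'':Y\to Z$ such that $h=\pi p''_A$ is $\tau$-crooked on each arm. Note that $h(o)=0$.

We check that $h$ is $\tau$-crooked on all of $Y_A$. Let $K$ and $L$ be intersecting subcontinua. If neither contains $o$, they lie in one arm. If both contain $o$, their images are initial segments of $I$ and so are nested. Suppose that $o\in K\setminus L$, and let $K_0$ be the intersection of $K$ with the arm containing $L$. Either $h(L)$ lies within $\tau$ of $h(K_0)$, and we are done, or $\min h(L)\leq\tau$. In the latter case we are also done, since $h(K)$ is an initial segment.

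Thus $jh$ is $\eps$-crooked. For $p=p'p''$ we have $d(jh,p_A)\leq\eps$, so $p_A$ is $3\eps$-crooked.
\end{proof}

For a system $X$, let $|X|$ be the inverse limit of the $X_A$ along inclusions. The group $S_\infty$ acts on this continuum by
\[
(gx)_A=(g^{-1}|_A)^*(x_{g^{-1}A}).
\]
The action is jointly continuous, because the coordinate $(gx)_A$ depends on $g$ only through $g^{-1}|_A$. This is the role that finite supports play in \cite{Mu}. A cover $Y\to X$ induces an equivariant surjection $|Y|\to|X|$.

\begin{lem}\label{tower}
For every system $X$ there are a continuous action of $S_\infty$ on $P$ and an equivariant surjection $P\to|X|$.
\end{lem}

\begin{proof}
Put $X^0=X$ and $A_n=\{0,\dots,n\}$. Suppose that covers $X^n\to\dots\to X^0$ have been constructed, and write $T_k=X^k_{A_k}$. Choose $\eps_n>0$ such that points of $T_n$ at distance at most $3\eps_n$ have images at distance at most $2^{-n}$ in every $T_k$ with $k\leq n$. Let $X^{n+1}\to X^n$ be given by Lemma~\ref{step} for $A_n$ and $\eps_n$.

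The space $Q=\varprojlim|X^n|=\varprojlim T_n$ is a nondegenerate continuum with a continuous action of $S_\infty$ and an equivariant surjection onto $|X|$. Let $r_n:Q\to T_n$ be the projections. Since $r_n$ factors through $X^{n+1}_{A_n}$, it is $3\eps_n$-crooked and lies within $\eps_n$ of a map factoring through some $h_n:Q\to I$.

If $h_n(x)=h_n(y)$, then $d(r_kx,r_ky)\leq2^{-n}$ for all $k\leq n$. So $Q$ is chainable. If $K,L\subseteq Q$ are intersecting continua, then, after possibly exchanging them, $r_n(K)$ lies within $3\eps_n$ of $r_n(L)$ for infinitely many $n$. Hence $r_k(K)\subseteq r_k(L)$ for all $k$, and $K\subseteq L$. By Fact~\ref{bing}, $Q$ is a pseudo-arc.
\end{proof}

\begin{thm}\label{main}
For every countable structure $M$, the topological group $\Aut(M)$ is isomorphic to a closed subgroup of $\Homeo(P)$.
\end{thm}

\begin{proof}
Since $\Aut(M)$ is isomorphic to a closed subgroup of $S_\infty$, it suffices to embed $S_\infty$. Let $X_A$ be the star with an arm of length $1$ for each $\xi\in\{0,1\}^A$, and let $\alpha^*$ send the arm $\xi$ to the arm $\xi\circ\alpha$. Then $|X|$ is the cone over $\{0,1\}^\omega$. Lemma~\ref{tower} gives a continuous homomorphism $\iota:S_\infty\to\Homeo(P)$.

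Fix $a\in\omega$ and let $r:P\to X_{\{a\}}$ be the projection. If $g(a)\neq a$, there is $\xi\in\{0,1\}^\omega$ with $\xi(a)\neq\xi(g^{-1}a)$. For a point $y\in P$ above the tip of the arm $\xi$, the points $r(y)$ and $r(gy)$ are the two tips of $X_{\{a\}}$. So the preimage under $\iota$ of the identity neighbourhood $\{h:d(rh,r)<2\}$ lies in the stabilizer of $a$. Hence $\iota$ is a topological embedding. Its image is a Polish subgroup and is therefore closed.
\end{proof}

\begin{cor}
A second countable locally compact group has a faithful continuous action on $P$ if and only if it is totally disconnected. In particular, all countable groups and all zero-dimensional compact metrizable groups act faithfully on $P$.
\end{cor}

\begin{proof}
If the group is totally disconnected, it has a countable base of open subgroups at the identity by van Dantzig's theorem, and so it embeds in $S_\infty$. Otherwise it contains a nondegenerate continuum, whereas $\Homeo(P)$ contains none \cite{Lconn}.
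\end{proof}

\section{Lifting Homeomorphisms}

Lewis \cite{Luniq} showed that homeomorphisms between continuous decompositions of $P$ into pseudo-arcs lift to $P$. We need such lifts with additional control, so we give a full proof.

A \emph{bundle} is an open surjection $q:Y\to X$ from a pseudo-arc onto a continuum, possibly a point, whose fibres $Y_x$ are nondegenerate continua. The fibres vary continuously with respect to $d_H$. A \emph{coordinate} is a map $Y\to I$ sending every fibre onto $I$. A map $Y\to\mathbb R$ which is nonconstant on every fibre becomes a coordinate after fibrewise affine rescaling.

\begin{lem}\label{rich}
Let $q:Y\to X$ be a bundle with a coordinate $u$, and let $c:X\times I\to I$ be a map such that every $c_x=c(x,\cdot)$ is onto. For each $\eps>0$ there is a coordinate $w$ with $|c(q,w)-u|<\eps$.
\end{lem}

\begin{proof}
Fix $0<\gamma<\min\{\eps/4,1/2\}$. Neither $Y^0=\{u\leq1-\gamma\}$ nor $Y^1=\{u\geq\gamma\}$ contains a fibre. By hereditary indecomposability, every component of $Y^0$, $Y^1$ or $Y^0\cap Y^1$ lies in a fibre. So each of these three compact sets has finite clopen partitions whose pieces have arbitrarily small images in $X$.

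It follows that there are locally constant $s_i:Y^i\to I$ with $|c(q,s_i)-i|<\gamma$ for $i=0,1$. Partition $Y^0\cap Y^1$ into finitely many clopen pieces $Z$ on which $s_0$ and $s_1$ are constant and $c_{q(y)}$ varies by less than $\gamma$. For each $Z$ choose $x\in q(Z)$ and a surjection $b:I\to I$ with $b(0)=s_0$ and $b(1)=s_1$. Then $c_xb$ is within $\gamma$ of a map $e:I\to I$ fixing $0$ and $1$. Apply Fact~\ref{factor} to $e$ and to the function $(u-\gamma)/(1-2\gamma)$ truncated to $I$, with error $\gamma$, obtaining $w_Z$.

Put $w=bw_Z$ on $Z$, $w=s_0$ on $\{u\leq\gamma\}$, and $w=s_1$ on $\{u\geq1-\gamma\}$. These definitions agree on overlaps, and $|c(q,w)-u|\leq4\gamma$. Every fibre contains a subcontinuum of $Y^0\cap Y^1$ joining $\{u=\gamma\}$ to $\{u=1-\gamma\}$. This continuum lies in a single $Z$, so $w$ maps it onto $I$.
\end{proof}

\begin{lem}\label{lift}
Let $q:Y\to X$ and $q':Y'\to X$ be bundles. Suppose that $u:Y\to\mathbb R$ and $u':Y'\to\mathbb R$ satisfy $d_H(u(Y_x),u'(Y'_x))<\tau$ for all $x$. Then there is a homeomorphism $g:Y\to Y'$ with $q'g=q$ and $|u'g-u|<\tau$.
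\end{lem}

\begin{proof}
For small $r>0$, rescaling an $r$-map $Y\to I$ gives a coordinate $w$ such that $(q,w)$ is an $r$-map onto $X\times I$. By a partition of unity, a given map $Y\to\mathbb R$ is then uniformly approximated by some $c(q,w)$, with error tending to $0$ with $r$. If the given map is a coordinate, we may rescale $c$ so that every $c_x$ maps onto $I$.

Suppose first that $u_0=u$ and $u'_0=u'$ are coordinates, and let $\gamma_0=\tau/4$. We construct coordinates $u_n,u'_n$ and numbers $\gamma_n>0$ by back and forth, and put
\[
R_n=\{(y,y'):q(y)=q'(y'),\ |u_n(y)-u'_n(y')|\leq3\gamma_n\}.
\]
For even $n$, choose a coordinate $u_{n+1}$ such that $(q,u_{n+1})$ is a $2^{-n}$-map and $|c(q,u_{n+1})-u_n|<\gamma_n$ for some $c$ as above. Lemma~\ref{rich} gives a coordinate $u'_{n+1}$ with $|c(q',u'_{n+1})-u'_n|<\gamma_n$. For sufficiently small $\gamma_{n+1}$ we have $R_{n+1}\subseteq R_n$, and every set $\{y:(y,y')\in R_{n+1}\}$ has diameter at most $2^{-n}$. For odd $n$, exchange $Y$ and $Y'$. Each $R_n$ is compact and projects onto both factors, so $\bigcap_nR_n$ is the graph of the required homeomorphism.

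In general, approximate $u$ by some $c(q,w)$, and replace $c(x,s)$ by $c(x,\max\{s,\gamma\})+\max\{\gamma-s,0\}$ with $\gamma>0$ small. This shows that we may assume $u$, and likewise $u'$, to be nonconstant on every fibre. Rescale both to coordinates and apply the first case with a sufficiently small error. Corresponding endpoints of $u(Y_x)$ and $u'(Y'_x)$ differ by less than $\tau$, uniformly in $x$, so the result follows.
\end{proof}

Let $C(P)$ be the compact space of subcontinua of $P$, including points, with the metric $d_H$. Those containing a given $x$ form an arc from $\{x\}$ to $P$, ordered by inclusion.

\begin{defi}
A \emph{level} is a closed set $\D\subseteq C(P)$ of nondegenerate continua which partition $P$; we allow $\D=\{P\}$. A \emph{lift} of a homeomorphism $\varphi:\D\to\D'$ between levels is a $g\in\Homeo(P)$ with $g(D)=\varphi(D)$ for all $D\in\D$.
\end{defi}

The quotient map $P\to\D$ is a bundle. Say that a level $\E$ \emph{strictly refines} $\D$ if each of its members is a proper subset of a member of $\D$. In that case $\E\to\D$ is also a bundle, by Fact~\ref{bing}.

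\begin{cor}\label{lifts}
Let $\varphi:\D\to\D'$ be a homeomorphism between levels.
\begin{enumerate}
\item[i)] $\varphi$ has a lift. If $\E$ and $\E'$ strictly refine $\D$ and $\D'$, there is a homeomorphism $\E\to\E'$ lying over $\varphi$.
\item[ii)] For each $\eps>0$ there is $\eta>0$, depending only on $\eps$, such that if $g\in\Homeo(P)$ and $d_H(\varphi D,gD)<\eta$ for all $D\in\D$, then $\varphi$ has a lift within $\eps$ of $g$.
\end{enumerate}
\end{cor}

\begin{proof}
Identify the two bases by $\varphi$ and apply Lemma~\ref{lift}. For i) take $u=u'=0$. For ii) take $u'=\sigma$ and $u=\sigma g$, where $\sigma:P\to I$ is an $\eps$-map.
\end{proof}

We next fix a way to measure continua. Write $P$ as an inverse limit of copies of $I$, with projections $\sigma_n$ for $n\geq1$. Choose $r_n\in(0,1]$ and $e_n\to0$ such that $|\sigma_nx-\sigma_ny|\leq2r_n$ implies $d(x,y)\leq e_n$. Put $a_1=1/2$, $a_{n+1}=a_nr_n/(2n)$ and
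\[
\mu(K)=\sum_{n\geq1}a_n\diam\sigma_n(K).
\]
Then $\sum_{n>m}a_n\leq a_mr_m/m$. The function $\mu:C(P)\to I$ is a Whitney map: it is continuous, vanishes on points and is strictly increasing. By compactness, nested continua whose values of $\mu$ are close are uniformly close in $d_H$.

Define the \emph{depth} of $K\in C(P)$ below a level $\D$ by
\[
\delta_\D(K)=\max\{0,\,1-\mu(K)/\mu(D)\},
\]
where $D$ is any member of $\D$ meeting $K$. This is well defined and continuous, and it is positive exactly when $K\subsetneq D$. For $0<\gamma<1$, the continua of depth $\gamma$ form a level $\D^\gamma$ strictly refining $\D$. Each continuum of depth at least $\gamma$ lies in a member of $\D^\gamma$.

The point of the next lemma is that $\beta$ does not depend on $\gamma$.

\begin{lem}\label{push}
For all $s,\eps\in(0,1)$ there is $\beta=\beta(s,\eps)\in(0,1)$ with the following property. For every level $\D$ on which $\mu\geq s$, and every $\gamma>0$, there is a lift $k$ of $\id_\D$ with $d(k,\id)<\eps$ such that
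\[
\delta_\D(kK)\geq\max\{\beta,(1-\eps)\delta_\D(K)\}\qquad\text{whenever }\delta_\D(K)\geq\gamma.
\]
\end{lem}

\begin{proof}
Choose $m$ with $e_m<\eps$ and $2/m\leq\eps s$. Put $\sigma=\sigma_m$ and $\beta=a_mr_m$. The first $m$ terms of $\mu(K)$ sum to $\mu_m(\sigma K)$, where $\mu_m$ is a continuous monotone function on subintervals of $I$ which vanishes on points. We have
\[
\mu_m(\sigma K)\leq\mu(K)\leq\mu_m(\sigma K)+\beta/m.
\]
Choose $0<\tau<r_m$ such that $\mu_m(J')\leq\mu_m(J)+\beta/m$ whenever $J'$ lies in the $\tau$-neighbourhood of $J$.

Decreasing $\gamma$, assume that $\gamma<1$ and that $d_H(\sigma E,\sigma D)<\tau$ whenever $E\in\D^\gamma$ lies in $D\in\D$. Take a homeomorphism $\psi:\D^\gamma\to\D^\beta$ over $\id_\D$. For $y\in E\in\D^\gamma$, let $u(y)$ be the point of the interval $\sigma(\psi E)$ nearest to $\sigma(y)$. Then $u$ is continuous. The nearest point retraction is $1$-Lipschitz and sends $\sigma D$ onto $\sigma(\psi E)$, so $d_H(u(E),\sigma(\psi E))<\tau$. By Lemma~\ref{lift}, $\psi$ has a lift $k$ with $|\sigma k-u|<\tau$. Moreover,
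\[
a_m\bigl(\diam\sigma D-\diam\sigma(\psi E)\bigr)\leq\mu(D)-\mu(\psi E)\leq\beta,
\]
so $|u-\sigma|\leq r_m$. Hence $|\sigma k-\sigma|\leq2r_m$ and $d(k,\id)<\eps$.

Let $\delta_\D(K)\geq\gamma$, so that $K$ lies in some $E\in\D^\gamma$. Then $kK\subseteq\psi E$ has depth at least $\beta$. The set $u(K)$ is a subinterval of $\sigma K$ or a point, whence $\mu(kK)\leq\mu(K)+2\beta/m$. Therefore
\[
\delta_\D(K)\leq\delta_\D(kK)+\eps\beta\leq(1+\eps)\delta_\D(kK),
\]
which gives the remaining inequality.
\end{proof}

\begin{lem}\label{steep}
Let $\varphi:\D\to\D'$ be a homeomorphism between levels, let $\Lambda\geq1$ and $0<\lambda<1$, and put $\theta(r)=\min\{1,\Lambda r\}$. Then $\varphi$ has a lift $g$ such that
\[
\delta_{\D'}(gK)\geq\lambda\,\theta(\delta_\D(K))\qquad\text{for all }K\in C(P).
\]
\end{lem}

\begin{proof}
Let $s\in(0,1)$ be a lower bound for $\mu$ on $\D\cup\D'$, and fix $\lambda_0\in(\lambda,1)$. We choose $\eps_n>0$ recursively, small enough that the numbers $\lambda_{n+1}=(1-\eps_n)\lambda_n$ stay above $\lambda$. Put $\beta_n=\beta(s,\eps_n)$ and $\gamma_n=\min\{\beta_n/\Lambda,2^{-n}\}$. We construct lifts $g_n$ of $\varphi$ such that
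\begin{equation}\label{approx}
\delta_{\D'}(g_nK)\geq\lambda_n\theta(\delta_\D(K))\qquad\text{whenever }\delta_\D(K)\geq\gamma_n.
\end{equation}
For $g_0$, use Corollary~\ref{lifts} to take a lift carrying $\D^{\gamma_0}$ to $(\D')^{\lambda_0}$. Given $g_n$, we first choose $\eps_{n+1}$, as specified below, and then a correction $k_n$ with $d(k_n,\id)<\eps_n$.

For even $n$, take $k_n$ from Lemma~\ref{push} for $\D$, $\eps_n$ and $\gamma_{n+1}$, and put $g_{n+1}=g_nk_n$. If $\delta_\D(K)\geq\gamma_{n+1}$, then $\delta_\D(k_nK)\geq\beta_n\geq\gamma_n$ and $\theta(\delta_\D(k_nK))\geq(1-\eps_n)\theta(\delta_\D(K))$. So \eqref{approx} persists.

For odd $n$, use compactness to find $\gamma'>0$ such that $\delta_\D(K)\geq\gamma_{n+1}$ implies $\delta_{\D'}(g_nK)\geq\gamma'$. Take $k_n$ from Lemma~\ref{push} for $\D'$, $\eps_n$ and $\gamma'$, and put $g_{n+1}=k_ng_n$. Let $\delta_\D(K)\geq\gamma_{n+1}$. If also $\delta_\D(K)\geq\gamma_n$, we lose at most the factor $1-\eps_n$ in \eqref{approx}. If not, then $\delta_{\D'}(g_{n+1}K)\geq\beta_n\geq\theta(\delta_\D(K))$. Again \eqref{approx} persists.

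When $\eps_{n+1}$ is chosen, $k_0,\dots,k_{n-1}$ are known. These include all earlier corrections on the same side as $k_{n+1}$. We can therefore choose $\eps_{n+1}$ so small that $k_{n+1}$ changes the partial product on its side by less than $2^{-n}$ in a complete metric on $\Homeo(P)$. Then $k_0k_2k_4\cdots$ and $\cdots k_5k_3k_1$ both converge. Hence the $g_n$ converge to a lift $g$ of $\varphi$, and \eqref{approx} gives the assertion because $\gamma_n\to0$.
\end{proof}

\section{Connectedness}

A \emph{cell} is the set of all lifts of a homeomorphism $\D\to\D'$ between levels. We call $\D$ its \emph{source} and $\D'$ its \emph{target}. The whole group is the cell with source and target $\{P\}$. A continuum containing a member of $\D$ is a union of members of $\D$, so it has the same image under all elements of the cell.

We show that a disconnection of a cell passes to smaller and smaller cells. The almost minimizing sequence in the proof is the device behind Ekeland's variational principle \cite{Ek}.

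\begin{lem}\label{descent}
Let a cell $C$ be the disjoint union of nonempty relatively open sets $U$ and $V$, and let $c>0$. Then some cell contained in $C$ meets both $U$ and $V$ and has $\mu\leq2c$ on its target.
\end{lem}

\begin{proof}
Let $\D_*$ be the source of $C$. Decreasing $c$, assume that $\mu>c$ on the target of $C$. By uniform continuity, each element of $C$ belongs to
\[
T=\{g\in C:\mu(gK)<c+L\mu(K)\text{ for all }K\in C(P)\}
\]
once $L$ is large. Fix $L\geq1$ such that $T$ meets both $U$ and $V$.

For $g\in C$ put $\nu_g(K)=\mu(K)(\mu(gK)-c)$. Where it is positive, $\nu_g$ is strictly increasing. On $\D_*$ it is positive and independent of $g$. For $0<s\leq1$ we thus have a level
\[
\D(g,s)=\{K: K\subseteq D\text{ and }\nu_g(K)=\min\{s,\nu_g(D)\}\text{ for some }D\in\D_*\}.
\]
Let $[g]_s\subseteq C$ be the cell with this source which contains $g$. If $h\in[g]_s$ and $s'\geq s$, then $\D(h,s')=\D(g,s')$ and $[h]_{s'}=[g]_{s'}$. Also $[g]_1=C$.

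Call $(g,s)$ \emph{good} if $[g]_s$ meets both $U\cap T$ and $V\cap T$. In that case every $K\in\D(g,s)$ satisfies
\[
(\mu(gK)-c)^2\leq L\nu_g(K)\leq Ls.
\]
So it suffices to find a good pair with $s\leq c^2/L$. Suppose there is none.

\medskip\noindent\emph{An almost minimizing sequence.}
Start with any $g_0\in C$ and $t_0=1$. Given a good pair $(g_n,t_n)$, put $C_n=[g_n]_{t_n}$ and
\[
m_n=\inf\{s\leq t_n:(g,s)\text{ is good for some }g\in C_n\}.
\]
Choose a good pair $(g_{n+1},t_{n+1})$ with $g_{n+1}\in C_n$, $t_{n+1}\leq t_n$ and $t_{n+1}<m_n+2^{-n}$. The cells $C_n$ decrease, and $t=\lim t_n$ is positive and satisfies
\begin{equation}\label{greedy}
m_n>t-2^{-n}\qquad\text{for all }n.
\end{equation}

\noindent\emph{The limit cell.}
Let $\kappa>0$ be the minimum of $t/2$ and the values of $\nu_g$ on $\D_*$. Suppose that $g\in C$, that $t/2\leq s\leq s'\leq1$, and that $K\in\D(g,s)$ lies in $K'\in\D(g,s')$. Both factors of $\nu_g(K)$ are at most $1$, hence at least $\kappa$. Consequently
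\[
\kappa\bigl(\mu(K')-\mu(K)\bigr)+\kappa\bigl(\mu(gK')-\mu(gK)\bigr)\leq\nu_g(K')-\nu_g(K)\leq s'-s.
\]
So there is a nondecreasing function $\omega$, independent of $g$ and tending to $0$ at $0$, with
\begin{equation}\label{modulus}
d_H(K,K')\leq\omega(s'-s),\qquad d_H(gK,gK')\leq\omega(s'-s).
\end{equation}
Let $D_n(x)$ be the member of $\D(g_n,t_n)$ containing $x$. The sequences $D_n(x)$ and $g_nD_n(x)$ decrease. By \eqref{modulus} they converge uniformly in $x$, to nondegenerate continua $D(x)$ and $D'(x)$. If $D_n(x)=D_n(y)$ for all $n$, then $D(x)=D(y)$ and $D'(x)=D'(y)$. Otherwise both pairs are disjoint. Hence the $D(x)$ and the $D'(x)$ form levels $\D$ and $\D'$, and $D(x)\mapsto D'(x)$ is a homeomorphism between them. All its lifts lie in $C$.

Take a lift $g$ from Lemma~\ref{steep}, with $\Lambda=2L/c$ and $\lambda=1-c/4$. By symmetry, assume that $g\in U$. Choose $0<\eps\leq c/8$ such that every element of $C$ within $2\eps$ of $g$ lies in $U$, and let $\beta=\beta(c,\eps)$.

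\medskip\noindent\emph{A good pair below the limit.}
Consider $0<\eta\leq t/2$ and $v\in C_n\cap V\cap T$. Put $\E=\D(v,t-\eta)$ and $\E'=v\E$. For $x\in E\in\E$, comparison with $D_n(x)$ and \eqref{modulus} give
\[
d_H(E,D(x))\leq2\omega(t_n-t+\eta),\qquad d_H(vE,gD(x))\leq2\omega(t_n-t+\eta).
\]
So $d_H(vE,gE)$ is uniformly small when $\eta$ is small and $n$ is large. By Corollary~\ref{lifts}.ii), the cell $[v]_{t-\eta}$ then contains some $h_0$ close to $g$. Moreover, uniformly over continua $K$ contained in members of $\E$, the number $\delta_\E(K)$ is close to $\delta_\D(K)$, and $\delta_{\E'}(h_0K)$ is close to $\delta_{\D'}(gK)$. We can therefore fix $\eta$, then $n$ with $2^{-n}<\eta$, and then $v$ and $h_0$, such that $d(h_0,g)<\eps$ and
\begin{equation}\label{nearsteep}
\delta_{\E'}(h_0K)\geq\lambda\,\theta(\delta_\E(K))-\eps\beta
\end{equation}
for all these $K$.

Since $v\in T$ and $\E$ is compact, there is $\gamma>0$ with $\mu(vE)<c+L\mu(E)-L\gamma$ for all $E\in\E$. Choose $\gamma'>0$ such that $\delta_\E(K)\geq\gamma$ implies $\delta_{\E'}(h_0K)\geq\gamma'$. As $\mu>c$ on $\E'$, Lemma~\ref{push} applies to $\E'$, $\eps$ and $\gamma'$ with our $\beta$, and gives a homeomorphism $k$. Put $h=kh_0$. Then $h\in[v]_{t-\eta}$ and $d(h,g)<2\eps$, so $h\in U$.

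We check that $h\in T$. If $K$ contains a member of $\E$, then $hK=vK$ and the required inequality holds. Otherwise $K$ lies in some $E\in\E$. Put $r=\delta_\E(K)$, so that $\mu(K)\geq\mu(E)-r$. If $r<\gamma$, then
\[
\mu(hK)\leq\mu(vE)<c+L\mu(E)-L\gamma\leq c+L\mu(K).
\]
If $r\geq\gamma$, then $r'=\delta_{\E'}(hK)$ satisfies $r'\geq\beta$ and, by \eqref{nearsteep}, $r'\geq(1-\eps)\lambda\theta(r)-\eps\beta$. Hence
\[
r'\geq(1-\eps)^2\lambda\,\theta(r)\geq(1-c/2)\,\theta(r).
\]
When $\theta(r)=1$, this gives $\mu(hK)\leq c/2$. When $\theta(r)=\Lambda r$, it gives $r'\geq Lr/c$, and so
\[
\mu(hK)=(1-r')\mu(vE)\leq\mu(vE)-Lr<c+L\mu(E)-Lr\leq c+L\mu(K).
\]

Thus $[v]_{t-\eta}$ contains both $h\in U\cap T$ and $v\in V\cap T$. It follows that $m_n\leq t-\eta<t-2^{-n}$, contradicting \eqref{greedy}.
\end{proof}

\begin{thm}\label{connected}
Every cell is connected. In particular, $\Homeo(P)$ is connected.
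\end{thm}

\begin{proof}
Suppose that a cell $C$ is the disjoint union of nonempty relatively open sets $U$ and $V$. Inversion maps cells to cells and exchanges source and target, so Lemma~\ref{descent} also holds with the source in place of the target. Applying the two versions alternately, we obtain cells $C\supseteq C_1\supseteq C_2\supseteq\cdots$, each meeting both $U$ and $V$, such that all members of the source and target of $C_n$ have diameter at most $1/n$.

Any $g,h\in C_n$ satisfy $d(g,h)+d(g^{-1},h^{-1})\leq2/n$. Cells are closed and this metric is complete, so the $C_n$ shrink to a point of $C$. That point lies in one of the open sets $U$, $V$, which then contains $C_n$ for large $n$. This is a contradiction.
\end{proof}

\begin{cor}
The group $\Homeo(P)$ has positive dimension, and each of its identity neighbourhoods contains a nontrivial closed connected subgroup.
\end{cor}

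\begin{proof}
For small $s>0$, let $\D=\mu^{-1}(s)$. The lifts of $\id_\D$ form a closed subgroup lying in the given neighbourhood. It is connected by Theorem~\ref{connected}, and nontrivial by Lemma~\ref{push} with $\gamma<\beta$.
\end{proof}

Our methods do not decide whether the dimension of $\Homeo(P)$ is infinite.

\end{document}
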